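\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\cop}{cop}
\DeclareMathOperator{\vc}{vc}
\DeclareMathOperator{\conv}{conv}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}

\title{A nearly optimal bound on the cop number in terms of vertex cover,
and Meyniel's conjecture up to a logarithmic factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every connected graph with vertex cover number $k$ has cop number
$O(\sqrt{k}\log k)$. This is optimal up to the logarithmic factor. The best
previous bound was $k^{1-o(1)}$. We also show that every connected $n$-vertex
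graph has cop number at most $(1+o(1))\sqrt n\ln n$. This improves the recent
bound $O(n^{3/4}\log n)$ and establishes Meyniel's conjecture up to one
logarithmic factor. Both results hold for strongly connected digraphs. The main
tool is a product inequality that compares a one-cop game with the game in which
the cop and the robber have exchanged positions.
\end{abstract}

\section{Introduction}

In the game of Cops and Robber on a finite graph $G$, the cops choose their
starting vertices and then the robber chooses his. The two sides then alternate,
cops first. On a side's turn, each of its pieces stays put or moves along an edge.
Several cops may share a vertex, and both sides have full information. The cops
win if a cop ever occupies the robber's vertex. The \emph{cop number} $\cop(G)$
is the least number of cops that can force a win. On a digraph, all moves must
follow the directions of the arcs. We write $\vc(G)$ for the vertex cover number
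of $G$, or of its underlying graph if $G$ is a digraph.

\subsection*{Previous results}

Let $G$ be a connected graph with $n$ vertices and $\vc(G)=k$. Gahlawat and
Zehavi~\cite{GZ} proved that $\cop(G)\le\lceil k/3\rceil+1$ and asked whether
$\cop(G)=o(k)$. Bose, Esperet, Hodor, Joret, Micek and Rambaud~\cite{BEHJMR}
answered this with the best bound known so far,
\[
 \cop(G)\le k\big/2^{(1-o(1))\sqrt{\log_2 k}} .
\]

Meyniel's conjecture (see~\cite{Frankl}) states that $\cop(G)=O(\sqrt n)$. For a
long time the best bound was $n/2^{(1-o(1))\sqrt{\log_2 n}}$, due to Lu and
Peng~\cite{LP}, Scott and Sudakov~\cite{SS}, and Frieze, Krivelevich and
Loh~\cite{FKL}. In November 2026, Erde~\cite{Erde} proved that
\[
 \cop(G)=O\big(D\sqrt n\,\ln n\,\ln(\Delta+1)\big)
 \quad\text{and}\quad
 \cop(G)=O\big(n^{3/4}\sqrt{\ln n\,\ln(\Delta+1)}\big),
\]
where $D$ is the diameter and $\Delta$ is the maximum degree. He reports that
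Geneson independently obtained essentially the same bound of order
$n^{3/4+o(1)}$. For strongly connected digraphs, the best bounds we know of are
$O(n(\log\log n)^2/\log n)$ from~\cite{FKL} and the bound $k$ observed
in~\cite{GZ}.

\subsection*{New results}

\begin{theorem}\label{thm:vc}
Let $G$ be a connected graph or a strongly connected digraph with
$\vc(G)=k\ge1$. Then
\[
 \cop(G)\le \sqrt{2k}\,\ln(2k)+2\log_2(k+1)+2 .
\]
\end{theorem}

\begin{theorem}\label{thm:n}
Let $G$ be a connected graph or a strongly connected digraph with $n$ vertices.
Then
\[
 \cop(G)\le \sqrt n\,\ln n+\log_2(n+1).
\]
\end{theorem}

The exponent $1/2$ is optimal in both theorems. A graph of girth at least $5$ has
cop number at least its minimum degree~\cite{AF}. The incidence graph of a
projective plane of order $q$ is $(q+1)$-regular, has girth $6$, and has
$k=n/2=q^2+q+1$. Its cop number therefore exceeds $\sqrt k$. We do not know
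whether the logarithmic factor can be removed, so Meyniel's conjecture itself
remains open.

Theorem~\ref{thm:vc} is a special case of the following result. A
\emph{chordless path} in a digraph is a directed path $v_1,\dots,v_\ell$ with no
arc from $v_i$ to $v_j$ for any $j\ge i+2$. In an undirected graph the term means
an induced path.

\begin{theorem}\label{thm:general}
Let $G$ be a connected graph or a strongly connected digraph. Let $X$ be a set of
$k\ge1$ vertices, and let $\ell\ge1$ be such that $G-X$ has no chordless path on
$\ell$ vertices. Then
\[
 \cop(G)\le \sqrt{k\ell}\,\ln(k\ell)+\ell\log_2(k+1)+\ell .
\]
\end{theorem}

Section~\ref{sec:cons} gives consequences for the other parameters and for the
algorithmic problem studied in~\cite{GZ}.

\subsection*{Method and credit}

Erde~\cite{Erde} shows that one cop can catch a robber who follows a random walk
of known distribution, and who ignores the cop, with probability
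$\Omega(n^{-1/2})$. He then covers all robber walks greedily. The number of walks
is exponential in their length, which causes the factor $D$ in his bound.

Our proof is also a greedy covering in which each cop takes an inverse square
root share. However, we cover only $m=k\ell$ \emph{targets}, each a pair
(vertex, time), instead of all walks. This requires one-cop guarantees that hold
against a robber who reacts to the cops. We call these guarantees
\emph{promises}. Lemma~\ref{lem:product} shows that if a cop at $c$ can promise
little against a robber at $r$, then a cop at $r$ can promise a lot against a
robber at $c$. Section~\ref{sec:team} uses this to recruit a team of cops one at
a time.

The product inequality is in the spirit of antiblocking duality~\cite{Fulkerson}
and of the lower bounds for two-party random selection in~\cite{GGL}. We also use
the method of conditional expectations~\cite{ES}, the classical greedy bound for
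dominating sets in tournaments, and the known idea of following the robber with a
train of cops~\cite{JKT,Liu,Sivaraman}. The only external result needed for
Theorems~\ref{thm:vc}--\ref{thm:general} is von Neumann's minimax theorem, in the
following form: a bilinear function on a product of two nonempty compact convex
subsets of Euclidean spaces has a saddle point.

\section{Reduction to a robber who visits $X$ often}\label{sec:reduction}

We regard an undirected edge as two opposite arcs, so from now on $G$ is a
strongly connected digraph. Let $N[v]$ consist of $v$ and its out-neighbours. A
\emph{walk} of length $p$ is a sequence $x_0,\dots,x_p$ with $x_{i+1}\in N[x_i]$
for all $i<p$. Let $d(v,z)$ be the least length of a walk from $v$ to $z$, and
let $D=\max_{v,z}d(v,z)$.

The cops pass their first turn. After that, a \emph{round} consists of a robber
move followed by a cop move. \emph{Time $t$} is the moment after round $t$, and
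$r_t$ is the robber's position at that time. Thus the cops know $r_t$ when they
choose their positions for time $t$.

The main work is to prove the following statement.

\begin{proposition}\label{prop:main}
Let $X\subseteq V(G)$ have size $k\ge1$, let $\ell\ge1$, and put $m=k\ell$. There
is an integer $H$ such that, from any position at time $0$, a team of
\[
 \lfloor\sqrt m\,\ln m\rfloor+\ell\,\lfloor\log_2(k+1)\rfloor
\]
cops can force one of the following outcomes:
\begin{itemize}
\item[(a)] the robber is caught by time $H$;
\item[(b)] $r_t\notin X$ for $\ell$ consecutive times $t\in\{1,\dots,H\}$.
\end{itemize}
\end{proposition}

A few additional cops rule out outcome (b).

\begin{lemma}\label{lem:train}
For every $\ell\ge1$, a team of $\ell$ cops has a strategy with the following
property. If the robber is never caught, then $r_{t+1},\dots,r_{t+\ell}$ is a
chordless path for all sufficiently large $t$.
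\end{lemma}

\begin{proof}
The cops maintain a walk $x_0,\dots,x_p$ with $p\ge\ell$, such that they stand on
$x_0,\dots,x_{\ell-1}$ and the robber stands on $x_p$. They all start on one
vertex $x$. The initial walk consists of $\ell$ copies of $x$ followed by a walk
from $x$ to $r_0$.

When the robber moves to $r'$, let $i\le p$ be the least index with
$r'\in N[x_i]$. If $i\le\ell-1$, the cop on $x_i$ catches him. Otherwise each cop
advances one step along the walk, and the walk is replaced by
$x_1,\dots,x_i,r'$. The new walk has length $i$, where $\ell\le i\le p$.

Suppose the robber is never caught. The length of the walk never increases, so it
is eventually a constant $p\ge\ell$, and from then on $i=p$ in every round. Hence,
for all large $t$, the walk at time $t$ is $r_{t-p},\dots,r_t$, and
\[
 r_{t+1}\notin N[r_s]\qquad\text{for } t-p\le s\le t-1 .
\]
Since $r_t\in N[r_{t-1}]$, this also gives $r_{t+1}\ne r_t$. So any $\ell$
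sufficiently late consecutive positions are distinct and form a chordless path.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:vc}--\ref{thm:general}, assuming
Proposition~\ref{prop:main}]
For Theorem~\ref{thm:general}, let $\ell$ cops follow Lemma~\ref{lem:train}. A
second team plays the strategy of Proposition~\ref{prop:main}, restarting it
every $H$ rounds. If the robber is never caught, then outcome (b) occurs in every
block of $H$ rounds. In a sufficiently late block this gives a chordless path on
$\ell$ vertices in $G-X$, a contradiction.

For Theorem~\ref{thm:vc}, apply Theorem~\ref{thm:general} with $\ell=2$ and $X$ a
minimum vertex cover. For Theorem~\ref{thm:n}, apply
Proposition~\ref{prop:main} with $\ell=1$ and $X=V(G)$, so that outcome (b) is
impossible.
\end{proof}

\section{Promises and the product inequality}\label{sec:promises}

Fix $X,k,\ell,m$ as in Proposition~\ref{prop:main}. In this section $H\ge\ell$ is
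an arbitrary integer. The set of \emph{targets} is
\[
 Y=X\times\{H-\ell+1,\dots,H\},\qquad |Y|=m .
\]
All vectors below lie in $\mathbb{R}^Y$, with the standard inner product and
norms. For a vector $a$ and a pair $(v,t)\notin Y$, we read $a(v,t)$ as $0$.

For a vertex $v$ and $0\le t\le H+1$, the set of targets that can still be
reached from $v$ at time $t$ is
\[
 L_t(v)=\{(z,s)\in Y:\ d(v,z)\le s-t\}.
\]
Directly from the definition, $L_{H+1}(v)=\emptyset$ and
\begin{align}
 L_t(v)&=\big(Y\cap\{(v,t)\}\big)\ \cup\bigcup_{v'\in N[v]}L_{t+1}(v')
   &&\text{for } t\le H,\label{eq:live}\\
 L_t(v)&=Y &&\text{for } t\le H-\ell-D.\label{eq:all}
\end{align}
Note that $(v,t)$ belongs to none of the sets $L_{t+1}(v')$.

For vertices $c,r$ we define a set $P_t(c,r)\subseteq[0,1]^Y$ of \emph{promises}
by downward induction on $t$. Let $P_{H+1}(c,r)=[0,1]^Y$. For $t\le H$ and
vertices $c,r'$, put
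\[
 Q_t(c,r')=\conv\bigcup_{c'\in N[c]}P_{t+1}(c',r').
\]
Then $P_t(c,r)$ is the set of all $u\in[0,1]^Y$ that satisfy the following two
conditions.
\begin{itemize}
\item[(P1)] If $c\ne r$, then $u(r,t)=0$.
\item[(P2)] For every $r'\in N[r]$ there is $q\in Q_t(c,r')$ such that
$u(y)\le q(y)$ for all $y\in L_{t+1}(r')$.
\end{itemize}
By induction, all the sets $P_t(c,r)$ and $Q_t(c,r')$ are compact and convex and
contain $0$.

Informally, $u\in P_t(c,r)$ describes a randomized strategy for a cop at $c$
against a robber at $r$ at time $t$. Along any robber walk that is at $z$ at time
$s$, the cop is also at $z$ at time $s$ with probability at least $u(z,s)$. The
proofs use only (P1) and (P2).

For a nonnegative vector $a$, define
\[
 h_t(c,r;a)=\max_{u\in P_t(c,r)}\ip{a}{u}\ \ge 0 .
\]

\begin{lemma}\label{lem:split}
Let $t\le H$, and let $a\ge0$ be supported on $L_t(r)$. Let $\hat a$ be obtained
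from $a$ by setting the coordinate $(r,t)$, if it exists, to zero. There are
vectors $a_{r'}\ge0$ for $r'\in N[r]$, with $a_{r'}$ supported on $L_{t+1}(r')$
and $\sum_{r'}a_{r'}=\hat a$, such that
\[
 h_t(c,r;a)\ \ge\ \one_{c=r}\,a(r,t)
   +\sum_{r'\in N[r]}\ \max_{c'\in N[c]}h_{t+1}(c',r';a_{r'}).
\]
\end{lemma}

\begin{proof}
Let $L'=\bigcup_{r'\in N[r]}L_{t+1}(r')$. By~\eqref{eq:live}, $\hat a$ is
supported on $L'$ and agrees with $a$ there. Let $\mathcal A$ be the set of all
families $(a_{r'})_{r'\in N[r]}$ of nonnegative vectors with the required
supports and with sum $\hat a$. This set is nonempty, compact and convex. So is
$\mathcal Q=\prod_{r'\in N[r]}Q_t(c,r')$.

Consider the bilinear function $\sum_{r'}\ip{a_{r'}}{q_{r'}}$, minimized over
$\mathcal A$ and maximized over $\mathcal Q$. Fix a saddle point
$\big((a_{r'}),(q_{r'})\big)$, and let $F$ be its value. Since $(q_{r'})$ is a
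maximizer against $(a_{r'})$,
\[
 F=\sum_{r'\in N[r]}\ \max_{q\in Q_t(c,r')}\ip{a_{r'}}{q}
  =\sum_{r'\in N[r]}\ \max_{c'\in N[c]}h_{t+1}(c',r';a_{r'}).
\]
Also, $(a_{r'})$ is a minimizer against $(q_{r'})$, and this minimization can be
carried out separately for each target. Hence
\[
 F=\sum_{y\in L'}a(y)u(y),\qquad\text{where}\quad
 u(y)=\min\{q_{r'}(y):\ r'\in N[r],\ y\in L_{t+1}(r')\}.
\]
Extend $u$ from $L'$ to $Y$ by setting $u(r,t)=\one_{c=r}$ if $(r,t)\in Y$, and
setting all remaining coordinates to $0$. Then $u$ satisfies (P1), and the
vectors $q_{r'}$ witness (P2). So $u\in P_t(c,r)$, and
$h_t(c,r;a)\ge\ip{a}{u}=\one_{c=r}\,a(r,t)+F$.
\end{proof}

\begin{lemma}[Product inequality]\label{lem:product}
Let $0\le t\le H+1$ and let $c,r$ be vertices. If $a\ge0$ is supported on
$L_t(r)$ and $b\ge0$ is supported on $L_t(c)$, then
\[
 h_t(c,r;a)\;h_t(r,c;b)\ \ge\ \ip{a}{b}.
\]
\end{lemma}

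\begin{proof}
We use downward induction on $t$. For $t=H+1$ we have $a=b=0$. Let $t\le H$.
Apply Lemma~\ref{lem:split} to $h_t(c,r;a)$ and to $h_t(r,c;b)$. This gives
decompositions $\hat a=\sum_{r'\in N[r]}a_{r'}$ and
$\hat b=\sum_{c'\in N[c]}b_{c'}$, where $\hat b$ is $b$ with the coordinate
$(c,t)$ set to zero. Put
\[
 A_{r'}=\max_{c'\in N[c]}h_{t+1}(c',r';a_{r'}),\qquad
 B_{c'}=\max_{r'\in N[r]}h_{t+1}(r',c';b_{c'}).
\]
The vector $a_{r'}$ is supported on $L_{t+1}(r')$, and $b_{c'}$ is supported on
$L_{t+1}(c')$. So for every $r'\in N[r]$ and $c'\in N[c]$, the induction
hypothesis gives
\[
 A_{r'}B_{c'}\ \ge\ h_{t+1}(c',r';a_{r'})\;h_{t+1}(r',c';b_{c'})
 \ \ge\ \ip{a_{r'}}{b_{c'}} .
\]
Since all terms are nonnegative, it follows that
\begin{align*}
 h_t(c,r;a)\,h_t(r,c;b)
 &\ge\Big(\one_{c=r}\,a(r,t)+\sum_{r'}A_{r'}\Big)
     \Big(\one_{c=r}\,b(c,t)+\sum_{c'}B_{c'}\Big)\\
 &\ge \one_{c=r}\,a(r,t)\,b(c,t)+\sum_{r',c'}\ip{a_{r'}}{b_{c'}}\\
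 &=\one_{c=r}\,a(r,t)\,b(c,t)+\ip{\hat a}{\hat b}\ =\ \ip{a}{b}.
\end{align*}
For the last equality, note that among the targets with time at most $t$, the
vector $a$ can be nonzero only at $(r,t)$, and $b$ only at $(c,t)$.
\end{proof}

The product inequality gives a small set of starting vertices, one of which is
good for the cop wherever in $X$ the robber stands.

\begin{lemma}\label{lem:stations}
Let $0\le t\le H-\ell-D$ and let $a\ge0$. There is a set $S_t(a)\subseteq X$ of
size at most $\lfloor\log_2(k+1)\rfloor$ with the following property. For every
$r\in X$ there are $c\in S_t(a)$ and $u\in P_t(c,r)$ such that
\[
 \ip{a}{u}\ \ge\ \|a\|_1/\sqrt m .
\]
\end{lemma}

\begin{proof}
For $c,r\in X$, say that $c$ \emph{beats} $r$ if $h_t(c,r;a)\ge\|a\|_2$.
By~\eqref{eq:all}, Lemma~\ref{lem:product} applies with $b=a$. Hence every vertex
of $X$ beats itself, and of any two vertices of $X$ at least one beats the other.
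By averaging, every nonempty $R\subseteq X$ contains a vertex that beats at least
$(|R|+1)/2$ vertices of $R$.

Start with $R=X$. While $R$ is nonempty, put such a vertex into $S_t(a)$ and
delete from $R$ all vertices that it beats. Each step divides $|R|+1$ by at least
$2$, so there are at most $\log_2(k+1)$ steps. At the end, every $r\in X$ is
beaten by some $c\in S_t(a)$. Finally, $\|a\|_2\ge\|a\|_1/\sqrt m$ by the
Cauchy--Schwarz inequality.
\end{proof}

\section{Assembling the team}\label{sec:team}

Each cop is either \emph{active} or \emph{in reserve}. At time $t$, an active cop
$i$ standing on $c_i$ holds a promise $u_i\in P_t(c_i,r_t)$. The \emph{risk
vector} $w\in[0,1]^Y$ is defined by
\[
 w(y)=\prod_{i\text{ active}}\big(1-u_i(y)\big).
\]
If there are no active cops, then $w$ is the all-ones vector.

\begin{lemma}\label{lem:step}
Suppose that the risk vector at time $t<H$ is $w$ and that the robber moves to
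$r_{t+1}$. Let $\lambda\ge0$ be supported on $L_{t+1}(r_{t+1})$. Then each active
cop $i$ can move to a vertex $c_i'\in N[c_i]$ and choose a promise
$u_i'\in P_{t+1}(c_i',r_{t+1})$, in such a way that the new risk vector $w'$
satisfies $\ip{\lambda}{w'}\le\ip{\lambda}{w}$.
\end{lemma}

\begin{proof}
By (P2), for each active cop $i$ there is a finitely supported probability
distribution on pairs $(c_i',u_i')$ of the required kind such that
$\mathbb{E}\,u_i'(y)\ge u_i(y)$ for all $y\in L_{t+1}(r_{t+1})$. Sample these
pairs independently. For each such $y$,
\[
 \mathbb{E}\,w'(y)=\prod_i\big(1-\mathbb{E}\,u_i'(y)\big)\le w(y).
\]
Hence $\mathbb{E}\ip{\lambda}{w'}\le\ip{\lambda}{w}$, so some outcome has the
required property.
\end{proof}

The cops simply choose such an outcome, so their strategy is deterministic.

We plan to activate cops one at a time until $\|w\|_1<1$.
Lemma~\ref{lem:stations} tells the reserve cops where to stand, but $w$ may
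change while they walk there. We handle this with a strictly concave potential,
for which a noticeable change in $w$ is itself progress.

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Let $J=\lfloor\sqrt m\ln m\rfloor+1$, so that the team has
$J-1+\ell\lfloor\log_2(k+1)\rfloor$ cops. Choose $\delta\in(0,1/3)$ so small that
\begin{equation}\label{eq:delta}
 (1-3\delta)J>\sqrt m\,\ln m .
\end{equation}
Put
\[
 M=J+\lceil m^3/\delta^3\rceil,\qquad H=(M+1)(D+\ell),
\]
and use the targets and promises of Section~\ref{sec:promises} for this $H$. The
cops have achieved their aim as soon as outcome (b) occurs. We may therefore
assume that the robber is in $X$ at least once in any $\ell$ consecutive times
from $\{1,\dots,H\}$, and we must catch him.

For $w\in[0,1]^Y$ define
\[
 \Psi(w)=\sum_{y\in Y}\big(w(y)-\delta\,w(y)^2\big).
\]
Then
\begin{equation}\label{eq:compare}
 (1-\delta)\|w\|_1\le\Psi(w)\le\|w\|_1 .
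\end{equation}
At time $0$ all cops are in reserve, so $\Psi(w)=(1-\delta)m$. The cops play a
sequence of \emph{stages}, and stop when a stage ends with $\|w\|_1<1$. They then
play an \emph{endgame}.

\medskip\noindent\textbf{One stage.}
Suppose a stage begins at time $t_0$ with risk vector $a$, where $\|a\|_1\ge1$.
Assume for now that
\begin{equation}\label{eq:feasible}
 \text{at most $J-1$ cops are active}\qquad\text{and}\qquad
 t_0\le(M-1)(D+\ell).
\end{equation}
We verify this below. Let $I=\{t_0+D+1,\dots,t_0+D+\ell\}$. Then
$\max I\le M(D+\ell)=H-D-\ell$, so~\eqref{eq:all} and Lemma~\ref{lem:stations}
apply at all times up to $\max I$.

There are at least $\ell\lfloor\log_2(k+1)\rfloor$ reserve cops. In the first $D$
rounds of the stage they move to occupy every vertex of
$\bigcup_{t\in I}S_t(a)$, and then they wait. The stage ends at the first time
$t\in I$ with $r_t\in X$.

In every round of the stage, the active cops apply Lemma~\ref{lem:step} with the
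fixed vector $\lambda$ given by $\lambda(y)=1-2\delta a(y)\ge0$. This is allowed
by~\eqref{eq:all}. Let $w$ be their risk vector at the final time $t$ of the
stage. Then $\ip{\lambda}{w-a}\le0$. Expanding the quadratic function $\Psi$
around $a$ gives
\begin{equation}\label{eq:taylor}
 \Psi(w)=\Psi(a)+\ip{\lambda}{w-a}-\delta\|w-a\|_2^2
 \ \le\ \Psi(a)-\delta\|w-a\|_2^2 .
\end{equation}
There are two cases.

\smallskip\noindent\emph{Case 1: $\|w-a\|_2>\delta/m$.}
No cop is activated. By~\eqref{eq:taylor},
\begin{equation}\label{eq:case1}
 \Psi(w)\le\Psi(a)-\delta^3/m^2 .
\end{equation}

\smallskip\noindent\emph{Case 2: $\|w-a\|_2\le\delta/m$.}
Since $r_t\in X$, Lemma~\ref{lem:stations} gives $c\in S_t(a)$ and
$u\in P_t(c,r_t)$ with $\ip{a}{u}\ge\|a\|_1/\sqrt m$. A reserve cop is standing
on $c$, and we activate it with the promise $u$. The risk vector becomes $w^+$,
where $w^+(y)=w(y)-w(y)u(y)$. Using $\|u\|_2\le\sqrt m$ and $\|a\|_1\ge1$, we get
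\[
 \ip{w}{u}\ \ge\ \ip{a}{u}-\|w-a\|_2\|u\|_2
 \ \ge\ \frac{\|a\|_1-\delta}{\sqrt m}
 \ \ge\ \frac{(1-\delta)\|a\|_1}{\sqrt m}
 \ \ge\ \frac{(1-\delta)\Psi(a)}{\sqrt m}.
\]
The function $x-\delta x^2$ has derivative at least $1-2\delta$ on $[0,1]$. Also
$\Psi(w)\le\Psi(a)$ by~\eqref{eq:taylor}, and
$(1-2\delta)(1-\delta)\ge1-3\delta$. Therefore
\begin{equation}\label{eq:case2}
 \Psi(w^+)\ \le\ \Psi(w)-(1-2\delta)\ip{w}{u}
 \ \le\ \Big(1-\frac{1-3\delta}{\sqrt m}\Big)\Psi(a).
\end{equation}

\medskip\noindent\textbf{There are enough cops and enough time.}
We prove~\eqref{eq:feasible} by induction over the stages. Suppose a stage is
about to begin with risk vector $a$, where $\|a\|_1\ge1$. Suppose that $f$
earlier stages ended in Case~1 and $j$ ended in Case~2, so that exactly $j$ cops
are active. No stage increases $\Psi$. By~\eqref{eq:compare}
and~\eqref{eq:case2},
\[
 1\le\|a\|_1\le\frac{\Psi(a)}{1-\delta}
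 \le m\exp\Big(-\frac{(1-3\delta)j}{\sqrt m}\Big).
\]
With~\eqref{eq:delta}, this gives $j\le J-1$. Since $0\le\Psi\le m$,
inequality~\eqref{eq:case1} gives $f\le m^3/\delta^3$. So there were
$f+j\le M-1$ earlier stages, each lasting at most $D+\ell$ rounds. This
proves~\eqref{eq:feasible}.

It also shows that at most $M$ stages are played. Hence the last stage ends at a
time $t_1\le H-D-\ell$, with a risk vector satisfying $\|w\|_1<1$.

\medskip\noindent\textbf{The endgame.}
Write $w_t$ for the risk vector at time $t\ge t_1$. The active cops maintain the
inequality
\begin{equation}\label{eq:invariant}
 \sum_{y\in L_t(r_t)}w_t(y)<1\qquad\text{for } t_1\le t\le H .
\end{equation}
It holds at time $t_1$. When the robber moves to $r_{t+1}$, they apply
Lemma~\ref{lem:step} with $\lambda$ the indicator vector of $L_{t+1}(r_{t+1})$.
This preserves~\eqref{eq:invariant}, because
$L_{t+1}(r_{t+1})\subseteq L_t(r_t)$ by~\eqref{eq:live}.

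By assumption, $r_t\in X$ for some $t\in\{H-\ell+1,\dots,H\}$. Then $(r_t,t)$ is
a target in $L_t(r_t)$, so $w_t(r_t,t)<1$ by~\eqref{eq:invariant}. Hence at time
$t$ some active cop $i$ holds a promise with $u_i(r_t,t)>0$. By (P1), this cop is
standing on $r_t$, and the robber is caught.
\end{proof}

This completes the proofs of Theorems~\ref{thm:vc}, \ref{thm:n}
and~\ref{thm:general}.

\section{Further consequences}\label{sec:cons}

Suppose that deleting $k$ vertices from a connected graph leaves a disjoint union
of cliques, or a disjoint union of stars. Gahlawat and Zehavi~\cite{GZ} bound the
cop number by $\lceil k/2\rceil+1$ in both cases, and
\cite[Theorem~2]{BEHJMR} improves this to $k/2^{(1-o(1))\sqrt{\log_2k}}$.

\begin{corollary}
Let $G$ be a connected graph and let $X$ be a set of $k\ge2$ vertices. If every
component of $G-X$ is a clique or a star, then $\cop(G)=O(\sqrt k\log k)$.
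\end{corollary}

\begin{proof}
The graph $G-X$ has no induced path on four vertices. Apply
Theorem~\ref{thm:general} with $\ell=4$.
\end{proof}

We also improve the running time $2^{O(k^2)}n^{O(1)}$ obtained in~\cite{GZ} for
the parameter $k=\vc(G)$.

\begin{corollary}
Given an integer $g\ge1$ and a connected $n$-vertex graph $G$ with
$\vc(G)=k\ge2$, one can decide whether $\cop(G)\le g$ in time
$2^{O(k^{3/2}\log k)}\,n^{O(1)}$.
\end{corollary}

\begin{proof}
Compute a minimum vertex cover in time $2^kn^{O(1)}$ by branching on edges. If
$g$ is at least the bound in Theorem~\ref{thm:vc}, answer yes. Otherwise
$g=O(\sqrt k\log k)$. In polynomial time, the kernelization of~\cite{GZ} either
solves the instance or returns an equivalent instance with the same $g$ and with
$n'\le k+2^k$ vertices. The algorithm of Petr, Portier and Versteegen~\cite{PPV}
solves that instance in time $O(g\,(n')^{g+2})=2^{O(k^{3/2}\log k)}$.
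\end{proof}

\begin{thebibliography}{99}

\bibitem{AF}
M.~Aigner and M.~Fromme, A game of cops and robbers,
\emph{Discrete Appl. Math.} 8 (1984), 1--12.

\bibitem{BEHJMR}
P.~Bose, L.~Esperet, J.~Hodor, G.~Joret, P.~Micek and C.~Rambaud,
Cops and robber in graphs with bounded vertex cover number,
arXiv:2602.07435 (2026).

\bibitem{Erde}
J.~Erde, A proof of the weak Meyniel Conjecture, arXiv:2611.36721 (2026).

\bibitem{ES}
P.~Erd\H{o}s and J.~L.~Selfridge, On a combinatorial game,
\emph{J. Combin. Theory Ser. A} 14 (1973), 298--301.

\bibitem{Frankl}
P.~Frankl, Cops and robbers in graphs with large girth and Cayley graphs,
\emph{Discrete Appl. Math.} 17 (1987), 301--305.

\bibitem{FKL}
A.~Frieze, M.~Krivelevich and P.-S.~Loh, Variations on cops and robbers,
\emph{J. Graph Theory} 69 (2012), 383--402.

\bibitem{Fulkerson}
D.~R.~Fulkerson, Blocking and anti-blocking pairs of polyhedra,
\emph{Math. Programming} 1 (1971), 168--194.

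\bibitem{GZ}
H.~Gahlawat and M.~Zehavi, Parameterized analysis of the Cops and Robber problem,
arXiv:2307.04594 (2023).

\bibitem{GGL}
O.~Goldreich, S.~Goldwasser and N.~Linial, Fault-tolerant computation in the full
information model, \emph{SIAM J. Comput.} 27 (1998), 506--544.

\bibitem{JKT}
G.~Joret, M.~Kami\'nski and D.~O.~Theis, The cops and robber game on graphs with
forbidden (induced) subgraphs, \emph{Contrib. Discrete Math.} 5 (2010), 40--51.

\bibitem{Liu}
M.~Liu, The cop number of graphs with forbidden induced subgraphs,
arXiv:1908.11478 (2019).

\bibitem{LP}
L.~Lu and X.~Peng, On Meyniel's conjecture of the cop number,
\emph{J. Graph Theory} 71 (2012), 192--205.

\bibitem{PPV}
J.~Petr, J.~Portier and L.~Versteegen, A faster algorithm for Cops and Robbers,
\emph{Discrete Appl. Math.} 320 (2022), 11--14.

\bibitem{SS}
A.~Scott and B.~Sudakov, A bound for the cops and robbers problem,
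\emph{SIAM J. Discrete Math.} 25 (2011), 1438--1442.

\bibitem{Sivaraman}
V.~Sivaraman, An application of the Gy\'arf\'as path argument,
arXiv:1903.01338 (2019).

\end{thebibliography}
\end{document}
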